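\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fB}{\mathfrak{B}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
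\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Harder--Narasimhan decomposition\\ of Lagrangian spheres on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every polarized K3 surface, we construct a Bridgeland stability condition on the Fukaya category whose central charge is the period and whose stable spherical objects are exactly the special Lagrangian spheres. Consequently, every Lagrangian sphere is an iterated cone of uniquely determined special Lagrangian spheres of non-increasing phase. This lifts a homological decomposition due to Lai, Lin and Schaffler to the Fukaya category. For an arbitrary K\"ahler class, we obtain the same decomposition for every sphere which becomes special after a deformation of the complex structure.
\end{abstract}

\section{Introduction}

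Special Lagrangian submanifolds \cite{HL82} are expected to be the building blocks of the Fukaya category of a Calabi--Yau manifold $(X,\omega,\Omega)$. Thomas and Yau \cite{Tho01,TY02} proposed that a graded Lagrangian has a special representative exactly when it is stable. Joyce \cite[Conjecture~3.2]{Joy15} recast this as the existence of a Bridgeland stability condition with central charge $\int\Omega$ whose stable objects are the special Lagrangians. For spheres in a K3 surface, the conjecture leads to the following statement.

\begin{quote}\it
In the Fukaya category, every graded Lagrangian sphere is an iterated cone of special Lagrangian spheres of non-increasing phase.
\end{quote}

Lai, Lin and Schaffler \cite[Theorem~1.1]{LLS20} verified the consequence of the conjecture in homology. They showed that Lagrangian classes are sums of special Lagrangian classes for a dense set of K\"ahler classes, which includes all polarizations. Their decomposition depends on choices and does not distinguish homologous Lagrangians. We construct the stability condition itself for every polarized K3 surface, and prove the statement above.

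\begin{thm}[$\subseteq$ Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
\label{thm:introMain}
Let $X$ be a K3 surface with a holomorphic volume form $\Omega$ and a Ricci-flat K\"ahler form $\omega$ of rational class. The split-closed derived Fukaya category of $(X,\omega)$ over the Novikov field has a unique locally finite stability condition with central charge $\int\Omega$ for which every special Lagrangian sphere is stable of its geometric phase. Moreover:
\begin{enumerate}
\item Every stable spherical object is isomorphic to a smooth embedded special Lagrangian sphere.
\item Every graded Lagrangian sphere $L$ has a filtration
\[
0=E_0\to E_1\to\cdots\to E_n\cong L
\]
whose cones $S_j$ are special Lagrangian spheres of phases $\phi_1\geq\cdots\geq\phi_n$. The $S_j$ are unique up to order, $[L]=\sum[S_j]$, and the $\phi_j$ lie in the range of the phase function of $L$.
\end{enumerate}
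\end{thm}

The polarized case of \cite[Theorem~1.1]{LLS20} says that the classes of Lagrangians decompose, while Theorem~\ref{thm:introMain} gives a canonical decomposition of the objects. For K\"ahler classes which need not be rational we prove the following.

\begin{thm}[$\subseteq$ Theorem~\ref{thm:deform}]
\label{thm:introDeform}
Let $\omega$ be any Ricci-flat K\"ahler form on any K3 surface. Then part~\textup{(2)} of Theorem~\ref{thm:introMain} holds for every Lagrangian sphere which becomes special after a deformation of the Calabi--Yau structure with $\omega$ fixed.
\end{thm}

The closest earlier result is due to Stoppa \cite{Sto26}. For the sphere mirror to the structure sheaf, near certain large complex structure limits, he shows that stability implies the existence of an isomorphic special Lagrangian. He assumes a compatibility between homological and Hodge-theoretic mirror symmetry, which is known for suitable quartics, double sextics and their mirrors, and he leaves the converse implication open. Theorem~\ref{thm:introMain} gives both implications for all spheres, in every degree and at every point of the moduli space. Lotay and Oliveira \cite{LO20} proved versions of the Thomas--Yau conjecture for circle-invariant Lagrangians in Gibbons--Hawking spaces. Kapota and Solomon \cite{KS26} derive stability conditions from conjectures on a geometric evolution, which they verify for the two-torus.

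The proof of Theorem~\ref{thm:introDeform} does not use mirror symmetry. The proof of Theorem~\ref{thm:introMain} relies on the mirror theorem in the preprint of Hacking and Keating \cite{HK25}, stated below as Theorem~\ref{thm:HK}. Together with \cite{Bri08}, that theorem already produces stability conditions, but it does not relate them to special Lagrangians. We therefore build a noetherian heart directly from special Lagrangian spheres and carry out Bridgeland's construction there. We make no claim about special Lagrangians of positive genus, and isomorphism in the Fukaya category is not known to imply Hamiltonian isotopy.

Section~\ref{sect:spheres} describes how special Lagrangian spheres break and recombine as the complex structure varies, and proves Theorem~\ref{thm:introDeform}. Section~\ref{sect:stab} constructs the stability condition near a cusp and then extends it over the whole moduli space.

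\section{Special Lagrangian spheres on K3 surfaces}
\label{sect:spheres}

Throughout this section the K\"ahler class is arbitrary. We first collect the standard facts that we need. We then identify a flop of the hyperk\"ahler rotation with a Dehn twist, and use this to control wall-crossing.

\subsection{Calabi--Yau structures with fixed symplectic form}

Let $X$ be a K3 surface with a Ricci-flat K\"ahler form $\omega$ and a holomorphic volume form $\Omega_X$. Let
\[
N=[\omega]^\perp\cap H^2(X,\bZ)
\]
be the Lagrangian lattice of \cite{LLS20}. A \emph{root} is a class $\delta\in N$ with $\delta^2=-2$, and $\rho_\delta(x)=x+(x\cdot\delta)\delta$ is its reflection.

Consider the classes $Z\in[\omega]^\perp\otimes\bC$ whose real and imaginary parts span a positive definite plane, and write $Z(\gamma)=Z\cdot\gamma$. Let $\cQ$ be the component containing $[\Omega_X]$, and let $\cQ_0\subseteq\cQ$ be the open set where $Z$ vanishes on no root. Since $\ker Z\subseteq[\omega]^\perp$ is negative definite, we have, as in \cite[Lemma~8.1]{Bri08},
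\begin{equation}
\label{eq:support}
\|\gamma\|\leq \mathrm{const}\cdot|Z(\gamma)|\quad\text{for all roots }\gamma,
\end{equation}
uniformly on compact subsets of $\cQ_0$. We call $|Z(\gamma)|$ the \emph{mass} of $\gamma$. Only finitely many roots have mass below a given bound.

Fix a fibrewise universal cover of the oriented Lagrangian Grassmannian bundle of $(X,\omega)$. It defines graded Lagrangians and graded symplectomorphisms \cite{Sei00}. A \emph{structure} is a pair $(\Omega,\vartheta)$ of the following kind. The form $\Omega$ is a $\mathrm{GL}_2^+(\bR)$-transform of a holomorphic volume form, for some complex structure in which $\omega$ is Ricci-flat K\"ahler. The \emph{phase function} $\vartheta$ is a continuous lift of $\frac1\pi\arg\Omega$ to the cover. The shift $[1]$ raises phases by $1$.

Let $\fB$ be the set of structures deformation equivalent to $\Omega_X$, modulo Hamiltonian isotopy. The period map
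\[
\fB\longrightarrow\cQ_0,\qquad b\longmapsto Z_b=[\Omega],
\]
is a connected covering, and representatives can locally be chosen to depend smoothly on $b$. This follows from the Torelli theorem and the surjectivity of the period map for marked K\"ahler K3 surfaces \cite[VIII.12, VIII.14]{BHPV04}, together with the theorems of Yau and Moser and $H^1(X,\bR)=0$. Compare \cite[\S3]{SS20}.

From now on a \emph{sphere} is a graded embedded Lagrangian sphere up to Hamiltonian isotopy. It is \emph{$b$-special of phase $\phi$} if it has a representative on which $\vartheta\equiv\phi$.

\subsection{Hyperk\"ahler rotation}

Write $\Omega=\alpha+i\eta$ and choose $t>0$ with $t^2\eta^2=\omega^2$. Then $\theta_b=\omega-it\eta$ is the holomorphic volume form of a complex structure $I_b$, and $\alpha$ is the sum of a Ricci-flat K\"ahler form for $I_b$ and a constant multiple of $\eta$. The special Lagrangian spheres of phase $0$ are the smooth rational curves of $(X,I_b)$; see \cite[\S2.2]{LLS20}. Other phases are reduced to this one by rotating $\Omega$.

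Roots are \emph{aligned} at $b$ if $Z_b$ maps them to one ray. A root is \emph{indecomposable} if it is not a sum of two or more aligned roots.

\begin{lemma}
\label{lem:roots}
Let $\gamma$ be a root with $Z_b(\gamma)\in\bR_{>0}e^{i\pi\phi}$.
\begin{enumerate}
\item A $b$-special sphere of class $\gamma$ and phase $\phi$ exists if and only if $\gamma$ is indecomposable. It is unique, and it remains special near $b$ with continuously varying phase.
\item If $\gamma$ is decomposable, there is a $b$-special sphere of phase $\phi$ and class $\delta\ne\pm\gamma$ such that $\rho_\delta\gamma$ is aligned with $\gamma$ and has smaller mass.
\item In either case $\gamma$ is a sum of classes of $b$-special spheres of phase $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $\phi=0$. By Riemann--Roch, $\gamma$ is effective on $(X,I_b)$. Some irreducible component $C$ has $m=-\gamma\cdot C>0$, and it is a smooth rational curve. Put $\delta=[C]$. One of the roots $\pm\rho_\delta\gamma=\pm(\gamma-m\delta)$ is effective. If $m\delta-\gamma$ is effective, then $|mC|=\{mC\}$ forces $\gamma=\delta$. Otherwise $\rho_\delta\gamma$ is effective and has smaller mass. Induction on the mass gives (3). The class of a smooth rational curve is indecomposable because $|C|=\{C\}$. This proves (2) and the existence and uniqueness in (1).

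Since $H^1(\cO(C))=0$, the curve deforms wherever its class remains of type $(1,1)$. This applies to every nearby structure after a small rotation. The resulting Lagrangian isotopy is Hamiltonian because $H^1(S^2,\bR)=0$.
\end{proof}

\subsection{Spheres in the Fukaya category}

Let $\bK$ be the complex Novikov field, which is algebraically closed. Let $\cD$ be the thick subcategory generated by spheres in the split-closed derived Fukaya category of $(X,\omega)$ over $\bK$. We use the following standard properties; see \cite[\S\S8--9]{Sei15}, \cite{SS20}, and also \cite{Oh11}.
\begin{itemize}
\item The spaces $\Hom^*(E,F)$ are finite dimensional, and $\Hom(E,F)\cong\Hom^2(F,E)^\vee$ functorially.
\item A sphere determines a spherical object up to isomorphism. For transverse representatives, $\Hom^*(L,L')$ is computed by a complex generated by $L\cap L'$ and graded by Maslov index. In particular $\chi(L,L')=-[L]\cdot[L']$.
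\item The graded Dehn twist $\tau_S$ satisfies $\tau_SL\cong T_SL$, where the autoequivalence $T_S$ is defined by the triangle $\Hom^*(S,E)\otimes S\to E\to T_SE$.
\end{itemize}
Our sign conventions are those of \cite{Joy15}, and the handedness of $\tau_S$ is fixed by $\tau_SS=S[-1]$. The other conventions in use give the opposite category.

The first part of the next lemma is the index argument of Thomas and Yau \cite{TY02}.

\begin{lemma}
\label{lem:vanish}
\begin{enumerate}
\item If $\min\vartheta|_L>\max\vartheta|_{L'}$ for some structure, then $\Hom(L,L')=0$. Hence, for $b$-special spheres $S,S'$ of phases $\phi,\phi'$,
\begin{equation}
\label{eq:range}
\Hom^i(S,S')\neq0\quad\Longrightarrow\quad\phi\leq\phi'+i\leq\phi+2.
\end{equation}
\item If $S\neq S'$ are $b$-special of the same phase, then $\Hom^*(S,S')$ is concentrated in degree $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
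The action of $\mathrm{GL}_2^+(\bR)$ preserves the order of phases, so we may take $\Omega$ holomorphic. After a small perturbation $L$ and $L'$ are transverse. An intersection point with characteristic angles $a_1,a_2\in(0,\pi)$ has index $\vartheta|_L-\vartheta|_{L'}+(a_1+a_2)/\pi>0$. This and duality give (1).

In (2) the classes of $S$ and $S'$ are linearly independent. A small change of $b$ therefore puts their phases in either order, and we apply \eqref{eq:range} to both orders.
\end{proof}

Let $\cS_b(\phi)\subseteq\cD$ be the extension closure of the $b$-special spheres of phase $\phi$. Between these spheres there are no morphisms of negative degree, and a morphism of degree zero is zero or invertible. So an iterated extension of their shifts can be rearranged to have decreasing shifts. It follows that $\cS_b(\phi)$ is the heart of a bounded t-structure on the triangulated category it generates. It has finite length, and its simple objects are the special spheres. Their homology classes define a \emph{class map} on this category, that is, an additive map $E\mapsto[E]\in N$ with $\chi(E,F)=-[E]\cdot[F]$.

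A \emph{special filtration} of $E$ at $b$ is a sequence $0=E_0\to\cdots\to E_n\cong E$ whose cones $S_j$ are $b$-special spheres of non-increasing phase. The factors $S_j$ are unique up to order, by Lemma~\ref{lem:vanish} and the usual Harder--Narasimhan and Jordan--H\"older arguments. The maps $S_1\to E$ and $E\to S_n$ are nonzero. Thus, if $E$ is a sphere $L$, the phases of the factors satisfy
\begin{equation}
\label{eq:bounds}
\min\vartheta|_L\leq\phi_j\leq\max\vartheta|_L.
\end{equation}

An object is \emph{rigid} if $\Hom^1(E,E)=0$. In the next two lemmas, $\cD_0\subseteq\cD$ is a full triangulated subcategory with a class map, and $\sigma$ is a locally finite stability condition \cite{Bri07} on $\cD_0$ with central charge $Z_b$. A \emph{first stable factor} of $E$ is a stable subobject, of the same phase, of its first Harder--Narasimhan factor. It has a nonzero map to $E$.

\begin{lemma}[Mukai; see \cite{HMS08}]
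\label{lem:mukai}
If $A\to E\to A'$ is a triangle in $\cD$ with $E$ rigid and $\Hom(A,A')=0$, then $A$ and $A'$ are rigid. The $\sigma$-stable factors of a rigid object of $\cD_0$ are spherical.
\end{lemma}

\begin{proof}
Consider the spectral sequence computing $\Hom^*(E,E)$ from the triangle. The only differential into $\Hom^1(A,A)\oplus\Hom^1(A',A')$ comes from $\Hom(A,A')$, and the only one out of it goes to $\Hom^2(A',A)$. Both spaces vanish, which proves the first claim.

Hence the Harder--Narasimhan factors $F$ of a rigid object are rigid. Let $A\subseteq F$ be stable of the same phase, and let $F'\subseteq F$ be the largest subobject which is an iterated extension of $A$. Then $F'$ and $F/F'$ are rigid. So $\chi(F',F')>0$, and $\chi(A,A)=2-\dim\Hom^1(A,A)$ is positive and even. Thus $A$ is spherical, and we continue with $F/F'$.
\end{proof}

We will recognize special spheres as stable objects by the following induction.

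\begin{lemma}
\label{lem:compare}
Let $\Sigma$ be a set of $b$-special spheres in $\cD_0$ on which the class map gives the homology class, and let $w$ be a map from $\Sigma$ to a well-ordered set. Assume the following for each $S\in\Sigma$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The geometric phase of $S$ and the phases of its $\sigma$-stable factors lie in one interval $(t,t+1]$.
\item If $S$ is not $\sigma$-stable and $A$ is a first stable factor of $S$, then $[A]$ is a sum of classes of spheres $S_j\in\Sigma$ which have the phase of $A$ and satisfy $w(S_j)<w(S)$.
\end{enumerate}
Then each $S\in\Sigma$ is $\sigma$-stable of its geometric phase. Moreover, a $\sigma$-stable spherical object belongs to $\Sigma$, up to isomorphism, if its class is a sum of classes of members of $\Sigma$ of its phase.
\end{lemma}

\begin{proof}
Suppose that $A$ is stable and spherical and that $[A]=\sum[S_j]$, with the $S_j$ stable of the phase of $A$. Then $2=\chi(A,A)=\sum\chi(S_j,A)$. For some $j$ there is thus a nonzero map between $S_j$ and $A$ in one direction, so $A\cong S_j$. This reduces the second claim to the first.

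By (a), a stable member of $\Sigma$ has the right phase. Let $S$ be a member which is not stable, with $w(S)$ minimal, and let $A$ be a first stable factor. By (a), the phase of $A$ is at least that of $S$. By (b) and the previous paragraph, $A$ is a special sphere different from $S$. The nonzero map $A\to S$ contradicts Lemma~\ref{lem:vanish}.
\end{proof}

\subsection{Flops and Dehn twists}

The idea of going around a wall by means of a Dehn twist is due to Thomas \cite[\S3]{Tho01}. We need it in the following form.

\begin{lemma}
\label{lem:flop}
Let $S$ be $b$-special of phase $0$ and class $\delta$, and put $\rho=\rho_\delta$. Let $b'$ be sufficiently close to $b$, with $Z_{b'}=x+iy$ and $y\cdot\delta\neq0$. Let $\epsilon=\pm1$ be the sign of $y\cdot\delta$, and let $b''$ be the point close to $b$ with $Z_{b''}=x+i\rho y$.

Then the segment from $x+iy$ to $\rho x+iy$ lies in $\cQ_0$, and its lift starting at $b'$ ends at $\tau_S^\epsilon b''$. The $b'$-special spheres of phase $0$ remain special of phase $0$ along this lift.
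\end{lemma}

\begin{proof}
Contract the curve $S\subseteq(X,I_b)$ to a node. By \cite{BW74,BR75}, the Kuranishi space of the nodal surface is the quotient of that of $(X,I_b)$ by the involution induced by $\rho$. The Kuranishi family of $(X,I_b)$ is a simultaneous resolution of the pulled back family. Hence the involution lifts to the complement of the exceptional curves. The lift is the identity on the central fibre, and it acts by $\rho$ on the cohomology of the fibres with no exceptional curve.

Choose representatives of the structures smoothly near $b$. We obtain biholomorphisms
\[
f\colon(X,I_{b''})\longrightarrow(X,I_{b'})
\]
which induce $\rho$ and tend to the identity in $C^\infty_{\mathrm{loc}}(X\setminus S)$ as $b'\to b$. Comparing cohomology classes gives $f^*\theta_{b'}=\theta_{b''}$, so $f^*\omega=\omega$. We grade $f$ so that it is close to the graded identity away from $S$.

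Write $\Omega_{b'}=\alpha_0+i\eta$. Then $f_*\Omega_{b''}=\alpha_1+i\eta$ with $[\alpha_1]=\rho x$. Modulo $\eta$, both $\alpha_0$ and $\alpha_1$ are Ricci-flat K\"ahler forms for $I_{b'}$. By convexity of the K\"ahler cone and Yau's theorem, the segment lifts to a path of structures $\alpha_t+i\eta$ with constant rotation $I_{b'}$. This proves the last assertion. The phase function at $t=1$ differs from $f_*\vartheta_{b''}$ by an even integer. Evaluating both on an $I_{b'}$-complex tangent line far from $S$ shows that this integer is zero. So the lift ends at $fb''$.

Fix a Weinstein neighbourhood $U$ of $S$. Outside a smaller one, the graph of $f$ is the graph of a small closed $1$-form over the diagonal. This form is exact because $H^1(X\setminus S,\bR)=0$. Cutting off a primitive, we find a small Hamiltonian diffeomorphism $h$ such that $h^{-1}f$ is supported in $U$ and trivially graded outside $U$. Every compactly supported symplectomorphism of $T^*S^2$ is isotopic, with compact support, to a power of the Dehn twist \cite{Sei08}. Hence $fb''=\tau_S^kb''$ for some $k$.

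The form $\eta$ vanishes nowhere on the $b'$-special representative of $S$. Along the lift, the phase function of this representative therefore stays strictly between $0$ and $\epsilon$. At $b''$ the sphere $S$ is special of phase $-\epsilon u$ for a small $u>0$, so at $\tau_S^kb''$ it is special of phase $k-\epsilon u$. Since $\Hom(S,S)\neq0$, Lemma~\ref{lem:vanish} gives $k=\epsilon$.
\end{proof}

In particular $\tau_S$ acts on $\fB$, covering $\rho_\delta$. For a $b$-special sphere $S$ of any phase, $\tau_Sb$ is the endpoint of the lift from $b$ of the path
\begin{equation}
\label{eq:halfturn}
Z_b+\tfrac12(1-u)Z_b(\delta)\,\delta,\qquad u\text{ running from $1$ to $-1$ just above }\bR.
\end{equation}
To see this, apply the lemma with $b'$ and $b''$ given by $u=1\pm it$ for small $t>0$. Along \eqref{eq:halfturn}, the number $Z(\delta)=uZ_b(\delta)$ makes half a turn counterclockwise.

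\subsection{Decomposing Lagrangian spheres}

The next proof is modelled on the use of reflection functors for preprojective algebras, as in \cite{SY13}.

\begin{prop}
\label{prop:local}
Let $\gamma$ be a root with $Z_b(\gamma)\in\bR_{>0}e^{i\pi\phi}$. If $b'$ is sufficiently close to $b$, then any $b'$-special sphere $S'$ of class $\gamma$ and phase in $(\phi-1,\phi+1)$ is an object of $\cS_b(\phi)$ of class $\gamma$.
\end{prop}

\begin{proof}
Assume $\phi=0$ and use induction on the mass of $\gamma$ at $b$. If $\gamma$ is indecomposable, apply Lemma~\ref{lem:roots}(1). Otherwise let $S$, of class $\delta$, be given by Lemma~\ref{lem:roots}(2). Being special is an open condition. So after a small perturbation and a small rotation of $b'$, we may assume that $S'$ has phase $0$ and $\im Z_{b'}(\delta)\neq0$.

By Lemma~\ref{lem:flop}, the sphere $S''=\tau_S^{-\epsilon}S'$ is $b''$-special of phase $0$ and class $\rho_\delta\gamma$. By induction it lies in $\cS_b(0)$ and has this class there.

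If $\epsilon=1$, then $S$ has negative phase at $b''$, so $\Hom^2(S,S'')=\Hom(S'',S)^\vee=0$. Since $S$ is simple, the evaluation map $\Hom(S,S'')\otimes S\to S''$ is injective in $\cS_b(0)$. Thus $S'\cong T_SS''$ is an extension of $\Hom^1(S,S'')\otimes S$ by the cokernel of this map. So it lies in $\cS_b(0)$ and has class $\gamma$. If $\epsilon=-1$, then $\Hom(S,S'')=0$, and the dual argument applies to $S'\cong T_S^{-1}S''$.
\end{proof}

Suppose that $S$ is special along a path $b_t$ for $t<1$, with phase tending to $\phi$. The proposition shows that $S\in\cS_{b_1}(\phi)$. Either $S$ is $b_1$-special, or it is an iterated extension of two or more $b_1$-special spheres of phase $\phi$. In the second case we say that $S$ \emph{breaks} at $b_1$.

\begin{prop}
\label{prop:open}
Let $E\in\cS_b(\phi)$ be rigid. At every $b'$ sufficiently close to $b$, it has a special filtration whose factors lie in $\cS_b(\phi)$, have phases in $(\phi-\frac12,\phi+\frac12)$, and have homology classes adding up to $[E]$.
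\end{prop}

\begin{proof}
Let $\Delta$ be the finite set of roots $\gamma$ with $Z_b(\gamma)\in(0,1]\cdot Z_b(E)$. Let $\cC\subseteq\cS_b(\phi)$ be the extension closure of the simple objects with class in $\Delta$. For $b'$ near $b$, the charge $Z_{b'}$ defines a stability condition on the triangulated category generated by $\cC$, in which $\cC$ has phases in $(\phi-\frac12,\phi+\frac12)$.

Let $\Sigma$ be the set of $b'$-special spheres with class in $\Delta$ and phase in this interval, and put $w=|Z_b|$. By Proposition~\ref{prop:local}, $\Sigma\subseteq\cC$. By \eqref{eq:support}, if $b'$ is close enough, any decomposition of $\gamma\in\Delta$ into roots aligned at $b'$ is also aligned at $b$. Its terms then lie in $\Delta$ and have $w\leq w(\gamma)$. Proper subobjects in $\cC$ have smaller $w$. Hence, by Lemma~\ref{lem:roots}(3), Lemma~\ref{lem:compare} applies at $b'$. The stable factors of $E$ are spherical with class in $\Delta$, so they belong to $\Sigma$.
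\end{proof}

\begin{thm}
\label{thm:deform}
Let $L$ be a sphere which is special at some point of $\fB$. Then $L$ has a special filtration at every point of $\fB$, and the classes of the factors add up to $[L]$. Along a smooth path $b_t$, $t\in[0,1]$, the largest and smallest phases of the factors are Lipschitz functions of $t$, with a constant independent of $L$.
\end{thm}

\begin{proof}
Let $b_t$ be a smooth path such that $L$ has a special filtration at $b_0$. By \eqref{eq:support} there is a constant $K$ with $|\frac{d}{dt}\log Z_{b_t}(\gamma)|\leq K$ for all roots $\gamma$.

Suppose that $L$ has a special filtration at $b_t$. Grouping the factors of equal phase gives objects of the categories $\cS_{b_t}(\phi)$, which are rigid by Lemma~\ref{lem:mukai}. By Proposition~\ref{prop:open}, $L$ has a special filtration at all nearby times $t'$, with the same total class. Let $m$ be the sum of the masses of the factors, and let $\phi^\pm$ be their extreme phases. The proposition also gives
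\[
|\log m(t')-\log m(t)|\leq K|t'-t|,\qquad \pi|\phi^\pm(t')-\phi^\pm(t)|\leq K|t'-t|
\]
for $t'$ near $t$. These inequalities then hold on every interval where the filtration exists.

Now suppose that the filtration exists for all $t<t_1$. The total mass and the phases are bounded. So there is a sequence $t\to t_1$ along which the ordered list of classes of the factors is constant and the phases converge, say to $\psi_1\geq\cdots\geq\psi_n$. By Proposition~\ref{prop:local}, the $j$th factor eventually lies in $\cS_{b_{t_1}}(\psi_j)$. Refining gives a special filtration at $b_{t_1}$ with the same total class. The theorem follows because $\fB$ is connected.
\end{proof}

Together with \eqref{eq:bounds}, this proves Theorem~\ref{thm:introDeform}.

\section{The stability condition of a polarized K3 surface}
\label{sect:stab}

We now assume that $[\omega]$ is rational, and rescale it to be primitive and integral of square $2g-2$. With $E_8$ negative definite, we have
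\[
N\cong U\oplus M,\qquad M=U\oplus E_8^{\oplus2}\oplus\langle2-2g\rangle.
\]
We write elements of $N$ as $(r,c,a)\in\bZ\oplus M\oplus\bZ$, with square $c^2-2ra$, and call $r$ the \emph{rank}. We will single out special spheres which behave like stable vector bundles and like sheaves on curves. From them we construct a noetherian heart, tilt it, and compare the resulting stable objects with the special spheres.

\subsection{Generators of the Fukaya category}

\begin{thm}[Hacking--Keating {\cite[Theorem~1.2 and \S\S1.3--1.4]{HK25}}]
\label{thm:HK}
The split-closed derived Fukaya category of $(X,\omega)$ over $\bC((q))$ is equivalent, as an $A_\infty$-category, to the bounded derived category of a projective K3 surface with geometric Picard lattice $M$. Line bundles correspond to Lagrangian spheres.
\end{thm}

Line bundles split-generate, so $\cD$ is this whole category with scalars extended to $\bK$. As an abstract field $\bK\cong\bC$. Thus $\cD\simeq D^b(Y)$ for a complex projective K3 surface $Y$. In particular $\cD$ is smooth and has a split-generator.

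The lattice $N$ is generated by the roots $(1,c,c^2/2+1)$ and the roots of rank zero. By Lemma~\ref{lem:roots}(3) it is generated by classes of spheres. Since $\chi(L,L')=-[L]\cdot[L']$, the spheres span a copy of $N$ in the numerical Grothendieck lattice $(K_{\mathrm{num}}(\cD),-\chi)$. The two lattices have the same rank and discriminant, so they coincide. This gives a class map on all of $\cD$.

The next lemma uses Seidel's split-generation argument \cite[\S9]{Sei15}.

\begin{lemma}
\label{lem:generate}
For every $b\in\fB$, the $b$-special spheres split-generate $\cD$.
\end{lemma}

\begin{proof}
For $g=2$, let $\mathbb A$ be the space of ternary sextics $f$, parametrizing the surfaces $y^2=f$. For $g\geq3$, let $\mathbb A$ be the space of pairs of binary forms of degrees $8$ and $12$, parametrizing the elliptic surfaces $y^2=x^3+f_8x+f_{12}$. We polarize the latter by the zero section plus $g$ fibres. In both cases the singular surfaces form an irreducible hypersurface $D\subseteq\mathbb A$. Its general point is a surface with one node, and a transverse disc there is a Lefschetz degeneration. The residue form trivializes the relative dualizing sheaf. The moduli space of polarized K3 surfaces of degree $2g-2$ is connected, so we can identify $(X,\omega)$ with a smooth fibre whose Ricci-flat structure lies in $\fB$.

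We claim that every vanishing cycle of this family is special at some point of $\fB$. Since $D$ is irreducible, any two vanishing cycles are related by parallel transport, so it suffices to treat one. The real surfaces with a node of real type $u_1^2+u_2^2+u_3^2=0$ are Zariski dense in $D$. Take a general one, a real transverse disc, and a K\"ahler form which conjugation reverses. Parallel transport preserves the real locus. So on one side of $D$, the vanishing cycle is the small spherical component of the real locus. Conjugation also reverses the Ricci-flat form, and the Moser isotopy can be chosen equivariant. The residue form is real on this sphere, which is therefore special. This proves the claim.

Let $\bC^*$ act on $\mathbb A$ with weight $2$, respectively with weights $(4,6)$. The action lifts to the surfaces, and the residue form has weight $-1$. So the graded monodromy along an orbit of the unit circle is $[\pm2]$. This orbit bounds a holomorphic disc, which meets $D$ transversally at general points after a small translation. Hence there are vanishing cycles $V_1,\dots,V_m$ such that $\tau_{V_1}\cdots\tau_{V_m}$ is graded isotopic to $[\pm2]$.

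For any sphere $L$, the cone of the natural map $L\to(T_{V_1}\cdots T_{V_m})^2L\cong L[\pm4]$ is generated by the $V_j$. This map is zero, so $L$ is a summand of a shift of its cone. Theorem~\ref{thm:deform}, applied to the $V_j$, finishes the proof.
\end{proof}

\subsection{Special spheres near a cusp}

For $z=B+iW\in M_\bC$ put $e^z=(1,z,z^2/2)$. Choose the component of the positive cone of $M_\bR$ such that $e^z\in\cQ$ when $W$ lies in it. For $Z=e^z$ and a root $\gamma=(r,c,a)$ with $r\neq0$, put $y=B-c/r$. Then
\begin{equation}
\label{eq:charge}
\re Z(\gamma)=\tfrac r2(W^2-y^2)-\tfrac1r,\qquad \im Z(\gamma)=-r\,y\cdot W.
\end{equation}
Since $y^2W^2\leq(y\cdot W)^2$, it follows that
\begin{equation}
\label{eq:sign}
r\neq0\ \text{ and }\ W^2>2+|\im Z(\gamma)|\quad\Longrightarrow\quad r\re Z(\gamma)>0.
\end{equation}
Suppose that a root $\gamma$ of any rank satisfies $W^2>2+|\im Z(\gamma)|$ and is a sum of aligned roots. Then the nonzero ranks of the summands all have one sign. If $\gamma$ has rank zero, so does every summand.

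We next choose a class $H$ in the positive cone. The lattice $M$ is spanned by isotropic vectors $u$ on the boundary of this cone which are orthogonal to a root: take an isotropic basis of $U$ and its images under Eichler transvections. Let $H$ be a positive integral combination of such vectors, with $H^2>0$, which is orthogonal to no root of $M$. Let $\cK$ be its Weyl chamber. If $u$ is orthogonal to the root $c$, then $nu\pm c$ are positive roots for $n\gg0$. So after replacing $H$ by a multiple, we have
\[
H=C_1+\cdots+C_m,\qquad H^2>2,
\]
where the $C_j$ are simple roots of $\cK$, possibly repeated.

Let $\cT=\{B+iW: W\in\cK,\ W^2>2\}$. This set is convex, and $e^z\in\cQ_0$ on it by \eqref{eq:sign}. Fix a lift $z\mapsto b(z)\in\fB$.

Let $C$ be a simple root. It is not a sum of two or more positive roots. So $(0,C,k)$ is indecomposable on the connected subset of $\cT$ where $W^2>2+W\cdot C$. On this subset there is therefore one sphere $S_{C,k}$ of class $(0,C,k)$ which is special with phase in $(0,1)$. Put
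\[
\Phi_C=T_{S_{C,-1}}T_{S_{C,0}}.
\]
The next lemma mirrors the identity $T_{\cO_C(-1)}T_{\cO_C}\cong-\otimes\cO(C)$ for a $(-2)$-curve \cite{IU05}. Its triangle is an instance of the factorization of twists in \cite{HLS16}.

\begin{lemma}
\label{lem:curve}
\begin{enumerate}
\item For $z\in\cT$, the functor $\Phi_C$ maps the $b(z)$-special spheres onto the $b(z+C)$-special spheres, preserving phases.
\item There is an exact functor $\iota\colon D^b(\bP^1_\bK)\to\cD$ with $\iota\cO(k)\cong S_{C,k}$ for all $k$. It has a left adjoint $\iota^*$, and the unit fits into a triangle $\Phi_C^{-1}E\to E\to\iota\iota^*E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $S_k=S_{C,k}$ and $\tau_k=\tau_{S_k}$. Take a general point $W_0$ of the facet $C^\perp$ of $\cK$ with $W_0^2>3$. Put $z(\xi)=iW_0-\xi C/2$ for $\xi$ in a thin strip around $\bR$. Then $Z(0,C,k)=\xi-k$. By \eqref{eq:sign}, $e^{z(\xi)}\in\cQ_0$ for $\xi\notin\bZ$, and only the roots $\pm(0,C,k)$ are killed at $\xi=k$. The reflection in $(0,C,k)$ acts by $\xi\mapsto2k-\xi$.

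Remove $\bR\setminus(k,k+1)$ from the strip, and let $b_k(\xi)$ be the lift which equals $b(z(\xi))$ for $\im\xi>0$. Applying \eqref{eq:halfturn} near $\xi=k$ and using uniqueness of lifts, we get
\[
\tau_kb_k(\xi)=b_{k-1}(2k-\xi).
\]
Thus $\tau_{-1}\tau_0b_0(\xi)=b_{-2}(\xi-2)$. Since $z(\xi-2)=z(\xi)+C$, this gives $\tau_{-1}\tau_0b(z)=b(z+C)$ at one point of $\cT$, and hence at all points. This proves (1).

For $\xi\in(k,k+1)$, the only roots with $Z\in(0,1)$ are $(0,C,k)$ and $-(0,C,k+1)$. Both are indecomposable, so $S_k$ and $S_{k+1}[-1]$ are $b_k(\xi)$-special of phase $0$. By Lemma~\ref{lem:vanish}(2), $\Hom^*(S_k,S_{k+1})$ is $\bK^2$ in degree $0$. The sphere $\tau_kS_{k+1}[-1]$ is $b_{k-1}(2k-\xi)$-special of phase $0$ and class $(0,C,k-1)$, so it equals $S_{k-1}$. We obtain triangles
\[
S_{k-1}\longrightarrow S_k^{\oplus2}\longrightarrow S_{k+1}.
\]
The components of the second map form a basis of $\Hom(S_k,S_{k+1})$. Applying $\Hom(-,S_k)$ shows that those of the first form a basis of $\Hom(S_{k-1},S_k)$.

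The category $D^b(\bP^1)$ is the derived category of the Kronecker quiver. So a basis of $\Hom(S_{-1},S_0)$ defines $\iota$, with $\iota\cO(k)=S_k$ for $k=-1,0$. Comparing the triangles above with the Euler sequences gives $\iota\cO(k)\cong S_k$ for all $k$ by induction. The left adjoint exists because $D^b(\bP^1)$ is saturated and $\cD$ is proper.

Let $F'$ be the fibre of $\iota^*E\to\Hom^*(E,S_{-1})^\vee\otimes\cO(-1)$. It is a sum of shifts of $\cO$. The unit induces a map $T_{S_{-1}}^{-1}E\to\iota F'$ with the same fibre as the unit. By the five lemma, this map identifies $\Hom^*(F',\cO)$ with $\Hom^*(T_{S_{-1}}^{-1}E,S_0)$. It is therefore the coevaluation map, and its fibre is $T_{S_0}^{-1}T_{S_{-1}}^{-1}E$.
\end{proof}

Put $\Phi=\Phi_{C_1}\cdots\Phi_{C_m}$. It takes $b(z)$-special spheres to $b(z+H)$-special spheres, and it acts on $N$ by $e^z\mapsto e^{z+H}$. There is a natural transformation $s\colon\mathrm{id}\to\Phi$ whose cones lie in the triangulated category generated by the $S_{C_j,k}$.

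Fix $B\in M_\bQ$. For $\zeta=\beta+i\lambda$ with $\lambda\geq1$, write $b_\zeta=b(B+\zeta H)$, with period $Z_\zeta$. Then $\im Z_\zeta=\lambda d_\beta$, where
\[
d(r,c,a)=H\cdot(c-rB),\qquad d_\beta=d-r\beta H^2.
\]
The function $d$ takes discrete values.

A \emph{torsion sphere} is a sphere of rank $0$ which is $b_\zeta$-special with phase in $(0,1)$ for all $\zeta$ with $\lambda$ sufficiently large. The $S_{C,k}$ are examples.

A \emph{bundle sphere} is a sphere which is $b(B'+iH)$-special of phase $0$ for some $B'\in M_\bR$. This notion does not depend on $B$, and it is preserved by each $\Phi_C^{\pm1}$. By \eqref{eq:sign}, a bundle sphere has positive rank. The roots with $Z>0$ at $B'+i\lambda H$ are those with $r>0$ and $H\cdot c=rH\cdot B'$. So a bundle sphere stays special of phase $0$ when we vary $\lambda\geq1$ and $B'$ with $H\cdot B'$ fixed.

\begin{lemma}
\label{lem:serre}
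Let $V$ be a bundle sphere.
\begin{enumerate}
\item For all $\zeta$ with $\lambda$ sufficiently large, $V$ is $b_\zeta$-special. Its phase lies in $(-1,1)$ and has the sign of $d_\beta(V)$. The phase tends to $-1$ as $\beta\to+\infty$, and to $0$ as $\lambda\to\infty$.
\item If $E$ is a bundle sphere or a torsion sphere, then $\Hom^*(\Phi^{-n}V,E)$ is concentrated in degree $0$ for $n\gg0$.
\item For each simple root $C$, the object $\iota^*V$ is a vector bundle on $\bP^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is the usual argument with nested semicircular walls. Translate $\zeta$ by a real number so that $Z_\zeta(V)=-\frac12rH^2(\zeta^2-p)$ with $p\in\bR$. Then $V$ is special on the line $\beta=0$, and hence also near $\zeta=i$.

For any root $\gamma$, the polynomial $Z_\zeta(\gamma)$ is a real multiple of $Z_\zeta(V)$ plus $q_1\zeta+q_0$, with $q_0,q_1\in\bR$. So $Z_\zeta(\gamma)/Z_\zeta(V)$ is real exactly when $q_1(|\zeta|^2+p)+2q_0\beta=0$. This ratio never vanishes for $\lambda\geq1$. Hence the set of roots aligned with $V$ is constant along each arc $\{|\zeta|^2+p=2x\beta,\ \lambda\geq1\}$, where $x\in\bR$.

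A point with $\beta\neq0$ and $\lambda$ large lies on such an arc of large radius $R$. One endpoint of the arc is at distance $|\sqrt{R^2+p}-\sqrt{R^2-1}|$ from $i$. So $V$ is special at this endpoint and does not break along the arc. The phase cannot reach $\pm1$, since $Z_\zeta(V)$ is positive whenever it is real. The limits follow from the formula for $Z_\zeta(V)$.

(2) The phase of $\Phi^{-n}V$ at $\zeta$ is that of $V$ at $\zeta+n$. Let $n\gg0$ and $\Hom^i(\Phi^{-n}V,E)\neq0$. Applying \eqref{eq:range} at a fixed point where $E$ has positive phase gives $i\leq0$. If $E$ is a bundle sphere, a fixed point where it has phase $0$ gives $i\geq0$. If $E$ is a torsion sphere, a point where $\Phi^{-n}V$ has phase $0$ gives $i\geq0$.

(3) A point where $V$ has phase $0$ shows that $\Hom^*(V,S_{C,k})$ lies in degrees $0$ and $1$. At a fixed point, the phase of $S_{C,k}$ tends to $1$ as $k\to+\infty$ and to $0$ as $k\to-\infty$. Use points where $V$ has negative and positive phase respectively. We find that $\Hom^*(\iota^*V,\cO(k))$ lies in degree $0$ for $k\gg0$ and in degree $1$ for $k\ll0$. The only indecomposable objects of $D^b(\bP^1)$ with this property are the line bundles.
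\end{proof}

\begin{lemma}
\label{lem:pieces}
Let $S$ be $b_{i\lambda_1}$-special with phase in $(0,1)$, where $\lambda_1\geq1$. Then $S$ is an iterated extension of objects with $d>0$, each of which is a torsion sphere, a bundle sphere, or the shift $V[1]$ of a bundle sphere. If $r(S)=0$ and $\lambda_1^2H^2>2+\lambda_1d(S)$, only torsion spheres are needed.
\end{lemma}

\begin{proof}
Put $K=d(S)$ and choose $\lambda_0\geq\lambda_1$ with $\lambda_0^2H^2>2+\lambda_0K$. For the last assertion take $\lambda_0=\lambda_1$. Call a sphere \emph{admissible} if it has $d\leq K$ and is $b_\zeta$-special with phase in $(0,1)$ at a point where either $\beta=0$, or $\lambda\geq\lambda_0$ and $r\beta\geq0$. Such a sphere has $d\geq d_\beta>0$. We prove the claim for every admissible $S'$ by induction on $d(S')$.

If $\lambda<\lambda_0$, first raise $\lambda$ to $\lambda_0$. If $r(S')\neq0$, then move $\beta$ in the direction of the sign of $r(S')$ until $d_\beta(S')=0$. If $r(S')=0$, let $\zeta$ range over the half-plane $\lambda\geq\lambda_0$.

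Suppose that $S'$ breaks at a point where $d_\beta(S')>0$. If $\lambda\geq\lambda_0$ there, then by \eqref{eq:sign} each piece has rank zero or rank of the sign of $r(S')$. If $\lambda<\lambda_0$, then $\beta=0$. In both cases the pieces are admissible with smaller $d$, and induction applies.

Suppose that there is no such break. If $r(S')=0$, then $S'$ is a torsion sphere. Otherwise, at the last point, $S'$ lies in $\cS_{b_\zeta}(0)$ if $r(S')>0$ and in $\cS_{b_\zeta}(1)$ if $r(S')<0$. Its simple factors are bundle spheres or their shifts, and they have $d=r\beta H^2>0$.
\end{proof}

\begin{prop}
\label{prop:bundles}
The bundle spheres split-generate $\cD$.
\end{prop}

\begin{proof}
Take $B=0$. Let $\cD'$ be the thick subcategory generated by the bundle spheres. It is invariant under $\Phi^{\pm1}$. By Lemmas~\ref{lem:generate} and~\ref{lem:pieces}, it suffices to show that each torsion sphere $S$ lies in $\cD'$. We use induction on $d(S)$.

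The root $(1,0,1)$ is indecomposable at $b_i$, since all roots aligned with it have positive rank. Let $O$ be the corresponding bundle sphere. We have $\chi(O,\Phi^nS)=\chi(O,S)+nd(S)$. So after replacing $S$ by $\Phi^nS$ with $n\gg0$, Lemma~\ref{lem:serre}(2) shows that $\Hom^*(O,S)$ is $\bK^h$ in degree $0$, with $h>0$.

The sphere $E=\tau_OS$ then fits into a triangle $S\to E\to O[1]^{\oplus h}$. Choose $\lambda$ such that $S$ is $b_{i\lambda}$-special, of phase $\phi$. By Theorem~\ref{thm:deform}, $E$ has a special filtration at $b_{i\lambda}$. By Lemma~\ref{lem:vanish} its phases lie in $[\phi,1]$. The factors of phase $1$ are shifts $V_j[1]$ of bundle spheres. The other factors have positive values of $d$, with sum $d(S)$.

Suppose that there are at least two other factors, or that there is only one and it has nonzero rank. Then Lemma~\ref{lem:pieces} and induction give $E\in\cD'$, and so $S\in\cD'$.

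It remains to exclude a single other factor $S'$ of rank $0$. In that case $\sum r(V_j)=h$ and
\[
Z_{i\lambda}(S')-Z_{i\lambda}(S)=\sum\bigl(Z_{i\lambda}(V_j)-r(V_j)Z_{i\lambda}(O)\bigr).
\]
By \eqref{eq:charge}, each summand is real and non-negative, and it vanishes only if $V_j=O$. Since $S'$ has phase at least $\phi$, all $V_j$ equal $O$. Hence $\Hom(O[1],E)\neq0$. But this space is $\Hom(T_O^{-1}O[1],S)=\Hom(O[2],S)=0$.
\end{proof}

\subsection{A noetherian heart}

By Proposition~\ref{prop:bundles}, some finite direct sum $G$ of bundle spheres split-generates $\cD$. From now on we take $B=c(G)/r(G)$. We treat $\Phi$ as an ample twist, in the spirit of \cite{AZ94,Min12}. Put
\[
G_n=\Phi^{-n}G,\qquad\Gamma^i(E)=\bigoplus_{n\geq0}\Hom^i(G_n,E).
\]
Composition with the maps $G_{n'}\to G_n$ for $n'\geq n$ makes $\Gamma^i(E)$ a graded module over the ring $R=\Gamma^0(G)$. By Lemma~\ref{lem:serre}(1) and \eqref{eq:range}, morphisms between bundle spheres have degrees in $[-1,3]$. So for each $E$ only finitely many $\Gamma^i(E)$ are nonzero.

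\begin{lemma}
\label{lem:noeth}
For every $E\in\cD$ and every $i$, the graded module $\Gamma^i(E)$ is noetherian.
\end{lemma}

\begin{proof}
The objects with this property form a triangulated subcategory. We first show that it contains $S_{C,k}$. By Lemma~\ref{lem:serre}(2), only $\Gamma^0(S_{C,k})=\bigoplus\Hom(\iota^*G_n,\cO(k))$ is in question. By parts (2) and (3) of that lemma, $\iota^*G_n$ is a sum of line bundles whose degrees tend to $-\infty$.

Let $J$ be a graded submodule, and let $F\subseteq\cO(k)$ be the sum of the images of its elements. Finitely many elements of $J$ give a map $P=\bigoplus G_{n_j}\to S_{C,k}$ such that $\iota^*P\to F$ is surjective. For $n\gg0$, every element of $J_n$ lifts to a map $\iota^*G_n\to\iota^*P$, that is, to a map $G_n\to\iota\iota^*P$. This lifts further to $G_n\to P$ by Lemma~\ref{lem:curve}(2), since $\Hom^1(G_n,\Phi_C^{-1}P)=0$. Thus $J$ is finitely generated.

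For general $E$ we follow \cite[Lemma~8.2]{ATV90}. Put $\Gamma=\Gamma^0(E[i])$. Composition with $s\colon G_{n+1}\to G_n$ is an operator of degree one on $\Gamma$. By naturality, images and preimages of submodules under $s$ are submodules, and $s$ preserves finite generation. In positive degrees $s\Gamma$ is the image of $\Gamma^0(\Phi^{-1}E[i])$. The cone of $\Phi^{-1}E[i]\to E[i]$ is generated by the $S_{C_j,k}$, so $\Gamma/s\Gamma$ is noetherian.

Suppose that $\Gamma$ is not noetherian, and let $J$ be maximal among its graded submodules which are not finitely generated. Put $J'=s^{-1}J\supseteq J$. Then $J/sJ'$ embeds in $\Gamma/s\Gamma$, so it is finitely generated. If $J'\neq J$, then $sJ'$ is finitely generated, and so is $J$. If $J'=J$, then lifts of generators of $J/sJ$ generate $J$, by induction on the degree. Both cases contradict the choice of $J$.
\end{proof}

Let $\cH^i(E)$ be the image of $\Gamma^i(E)$ in the category of noetherian graded $R$-modules modulo finite dimensional ones. Each $G_n$ split-generates $\cD$, so $\cH^*(E)=0$ only if $E=0$.

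\begin{prop}
\label{prop:heart}
The conditions $\cH^{>0}=0$ and $\cH^{<0}=0$ define a bounded t-structure on $\cD$. Its heart $\cA$ is noetherian and contains all bundle spheres and torsion spheres.
\end{prop}

\begin{proof}
Identify $\cD$ with the perfect modules over the dg algebra $A=\mathrm{REnd}(G)$. Since $A$ is smooth, the diagonal bimodule is a summand of a finite extension of shifts of $A\otimes A^{\mathrm{op}}$. This has two consequences. First, a module with finite dimensional total cohomology is perfect. Second, there is a constant $c_0$ such that $\Hom(E,F)=0$ whenever the degrees occurring in $\Hom^*(G,E)$ and in $\Hom^*(G,F)$ are more than $c_0$ apart. Applying this to $\Phi^nE$ and $\Phi^nF$ with $n\gg0$, we get
\begin{equation}
\label{eq:gap}
\Hom(E,F)=0\quad\text{if $|i-j|>c_0$ whenever $\cH^i(E)\neq0$ and $\cH^j(F)\neq0$.}
\end{equation}

Given $E$ and $n_0$, put $E_0=E$ and choose triangles
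\[
P_k[k]\longrightarrow E_k\longrightarrow E_{k+1},\qquad k\geq0,
\]
where $P_k$ is a finite sum of objects $G_n$ with $n\geq n_0$, and $\cH^0(P_k)\to\cH^{-k}(E_k)$ is surjective. This is possible by Lemma~\ref{lem:noeth}. We have $\cH^i(P_k)=0$ for $i\neq0$. Hence $\cH^i(E_k)=0$ for $-k<i\leq0$, and $\cH^i(E_k)=\cH^i(E)$ for $i>0$ and for $i<-k$.

Suppose that $\cH^{>0}(E)=0$ and $\cH^{\leq0}(F)=0$. Choose $n_0$ with $\Hom^{\leq0}(G_n,F)=0$ for $n\geq n_0$. Then each map $\Hom(E_{k+1},F)\to\Hom(E_k,F)$ is surjective. By \eqref{eq:gap}, $\Hom(E_k,F)=0$ for $k\gg0$. So $\Hom(E,F)=0$.

For arbitrary $E$, let $E_\infty$ be the homotopy colimit of the $E_k$ in the derived category of $A$. For fixed $i$, the modules $\Gamma^i(E_k)$ stabilize, because $\Gamma^j(P_k)=0$ for $j>3$. So each $\Hom^i(G,E_\infty)$ is finite dimensional. By \eqref{eq:gap} it vanishes unless $i$ is within $c_0$ of a degree where $\cH^*(E)\neq0$. Thus $E_\infty\in\cD$. We have $\cH^{\leq0}(E_\infty)=0$, and the fibre of $E\to E_\infty$ has $\cH^{>0}=0$. This is the truncation triangle.

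The functor $\cH^0$ is exact on $\cA$ and kills no nonzero object, so $\cA$ is noetherian. The last claim is Lemma~\ref{lem:serre}(2).
\end{proof}

\subsection{Tilting the heart}

We now check that Bridgeland's construction \cite[\S\S6--7]{Bri08} applies to $\cA$. For $\beta\in\bQ$ put $\ell_\beta(v)=-e^{B+\beta H}\cdot v$, and write $\ell=\ell_0$. Then
\[
Z_{\beta+i}=\tfrac12H^2r-\ell_\beta+id_\beta.
\]
By the choice of $B$, there is a constant $t$ such that
\[
\chi(G_n,E)=r(G)\bigl(\tfrac12H^2r(E)n^2+d(E)n+\ell(E)\bigr)+t\,r(E).
\]
For $0\neq E\in\cA$ this is positive when $n\gg0$. So $(r,d_\beta,\ell_\beta)$ is lexicographically positive on nonzero objects of $\cA$.

Call an object of $\cA$ \emph{torsion-free} if it has no nonzero subobject of rank $0$. Since $\cA$ is noetherian, maximal subobjects of rank $0$ and saturations exist. A torsion-free object has a filtration whose factors are torsion-free with no subobject of intermediate rank. Hence $d$ is bounded above on its subobjects, and it has a largest subobject of maximal slope $d/r$.

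If every nonzero endomorphism of $F\in\cA$ is injective, then $\Hom(F,F)=\bK$, and duality gives $[F]^2\geq-2$. Now $[F]^2=(c-rB-r\beta H)^2-2r\ell_\beta$, and $M$ has signature $(1,18)$. So in this case
\begin{equation}
\label{eq:bog}
2r(F)\ell_\beta(F)\leq d_\beta(F)^2/H^2+2.
\end{equation}

Let $\mathsf T_\beta\subseteq\cA$ consist of the objects all of whose quotients have $r=0$ or $d_\beta>0$. Let $\mathsf F_\beta$ consist of the torsion-free objects all of whose subobjects have $d_\beta\leq0$. By the slope filtration this is a torsion pair. Let $\cA_\beta=\langle\mathsf F_\beta[1],\mathsf T_\beta\rangle$ be the tilted heart.

\begin{lemma}
\label{lem:tilt}
For $\beta\in\bQ$, the pair $\sigma^\beta=(Z_{\beta+i},\cA_\beta)$ is a locally finite stability condition on $\cD$.
\end{lemma}

\begin{proof}
We have $d_\beta\geq0$ on $\cA_\beta$. A nonzero object of $\mathsf T_\beta$ with $d_\beta=0$ has $r=0$, so its charge is $-\ell_\beta<0$. An object $F\in\mathsf F_\beta$ with $d_\beta=0$ is an extension of slope-stable torsion-free objects with $d_\beta=0$. By \eqref{eq:bog}, $\ell_\beta(F)\leq r(F)$. So $Z_{\beta+i}(F[1])<0$ if $F\ne0$. Thus $Z_{\beta+i}$ is a stability function. Its image is discrete, so it suffices to show that $\cA_\beta$ is noetherian \cite[Proposition~4.10]{MS17}.

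Fix a torsion-free object $F$. We claim that $\ell_\beta(F')$ is bounded above as $F'$ ranges over the torsion-free objects containing $F$ with $r(F'/F)=d(F'/F)=0$. If $F$ has no subobject of intermediate rank, then neither has $F'$, and \eqref{eq:bog} applies to $F'$. Otherwise choose a saturated $F_1\subseteq F$ of intermediate rank, and let $F_1'$ be its saturation in $F'$. Induction on the rank, applied to $F_1\subseteq F_1'$ and to $F/F_1\subseteq F'/F_1'$, proves the claim.

Let $K_1\subseteq K_2\subseteq\cdots\subseteq E$ be a chain in $\cA_\beta$, and write $H^j$ for cohomology in $\cA$. After dividing by some $K_j$, we may assume that $d_\beta(K_j)=0$ and $H^0(E)\cong H^0(E/K_j)$ for all $j$. We then have exact sequences
\[
0\to H^{-1}(E)/H^{-1}(K_j)\to H^{-1}(E/K_j)\to H^0(K_j)\to0.
\]
The subobjects $H^{-1}(K_j)$ stabilize, the middle term is torsion-free, and the last term has $r=d=0$. By the claim, the numbers $Z_{\beta+i}(K_j)\leq0$ are bounded. They are discrete and decrease at each strict inclusion, so the chain stabilizes.
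\end{proof}

\begin{lemma}
\label{lem:slope}
Every bundle sphere $V$ is torsion-free and slope-semistable in $\cA$.
\end{lemma}

\begin{proof}
Suppose that the maximal subobject $V_0\subseteq V$ of rank $0$ is nonzero. It is rigid by Lemma~\ref{lem:mukai}. On the objects of rank $0$ in $\cA$, the charge $Z_{i\lambda}=-\ell+i\lambda d$ is a discrete stability function. It defines a stability condition on the triangulated category they generate, and the stable objects do not depend on $\lambda$. Let $A\subseteq V_0$ be a first stable factor. It is spherical, so $0<d(A)\leq d(V_0)$, because $H$ is orthogonal to no root.

Take $\lambda\gg0$, and let $\Sigma$ be the set of $b_{i\lambda}$-special spheres of rank $0$ with phase in $(0,1)$ and $d\leq d(V_0)$. They lie in $\cA$ by Lemma~\ref{lem:pieces}. A proper subobject of $S\in\Sigma$ whose phase is at least that of $S$ has smaller $d$. By \eqref{eq:sign} and Lemma~\ref{lem:roots}(3), Lemma~\ref{lem:compare} applies with $w=d$, and it shows that $A$ is $b_{i\lambda}$-special. As $\lambda\to\infty$, the phase of $A$ tends to $\frac12$ and that of $V$ tends to $0$. This contradicts $\Hom(A,V)\neq0$. So $V$ is torsion-free.

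We prove semistability by induction on $r(V)$. Suppose that the largest subobject $F$ of maximal slope is not $V$. Then $r(F)<r(V)$, and $d_\beta(F)=0>d_\beta(V)$ for some $\beta\in\bQ$. The object $F[1]$ is rigid by Lemma~\ref{lem:mukai}, and it is $\sigma^\beta$-semistable of phase $1$.

Let $\Sigma$ consist of the shifts $V'[1]$ of the bundle spheres with $d_\beta(V')=0$ and $r(V')\leq r(F)$. By induction they are $\sigma^\beta$-semistable of phase $1$. The rank is non-positive on semistable objects of phase $1$. So a first stable factor of $F[1]$, or of a member of $\Sigma$, has $|r|\leq r(F)$. By Lemma~\ref{lem:roots}(3) at $b_{\beta+i}$, its class is a sum of classes from $\Sigma$. Lemma~\ref{lem:compare}, with $w$ the mass, now gives a member $V'[1]\in\Sigma$ with $\Hom(V',F)\neq0$. Hence $\Hom(V',V)\neq0$. But at $b_{\beta+i\lambda}$ with $\lambda\gg0$, the sphere $V'$ has phase $0$ and $V$ has negative phase. This contradicts Lemma~\ref{lem:vanish}.
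\end{proof}

\subsection{Stable objects and special Lagrangians}

A stability condition on $\cD$ is \emph{adapted} to $b$ if it is locally finite, has central charge $Z_b$, and makes every $b$-special sphere stable of its geometric phase.

\begin{thm}
\label{thm:main}
For every $b\in\fB$ there is a unique stability condition $\sigma_b$ adapted to $b$. Every $\sigma_b$-stable spherical object is isomorphic to a $b$-special sphere, and every rigid object of $\cD$ has a special filtration at $b$.
\end{thm}

\begin{proof}
\emph{Existence at one point.} We show that $\sigma^0$ is adapted to $b_i$. Let $\Sigma$ be the set of $b_i$-special spheres with phase in $(0,1]$. By Lemmas~\ref{lem:pieces} and~\ref{lem:slope}, $\Sigma\subseteq\cA_0$. Put $w=(d,0)$ if $d>0$ and $w=(0,|Z_i|)$ if $d=0$, ordered lexicographically. A proper subobject of $S\in\Sigma$ whose phase is at least that of $S$ has smaller $w$. So Lemmas~\ref{lem:roots}(3) and~\ref{lem:compare} give the claim.

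\emph{Existence everywhere.} Let $b(t)$, $t\in[0,1]$, be a smooth path in $\fB$ starting at $b_i$. By \cite[Proposition~8.3]{Bri08}, the locally finite numerical stability conditions on $D^b(Y)$ with central charge in $\cQ_0$ form a covering space of $\cQ_0$. Lift $Z_{b(t)}$ to a path $\sigma(t)$ starting at $\sigma^0$.

Choose $\varepsilon>0$ such that the following hold whenever $|t-t_0|<\varepsilon$. The slicings of $\sigma(t)$ and $\sigma(t_0)$ are at distance less than $\frac1{10}$, and the extreme phases in Theorem~\ref{thm:deform} change by less than $\frac1{10}$. It suffices to show that if $\sigma(t_0)$ is adapted to $b(t_0)$, then $\sigma(t)$ is adapted to $b(t)$.

Let $S$ be $b(t)$-special of phase $\phi$. By Theorem~\ref{thm:deform}, it is an iterated extension of $b(t_0)$-special spheres with phases within $\frac1{10}$ of $\phi$. These are $\sigma(t_0)$-stable. So the $\sigma(t)$-stable factors of $S$ have phases within $\frac15$ of $\phi$. These phases differ from one another by less than $\frac12$. Hence, if $S$ is not stable, each factor has smaller mass than $S$. Lemma~\ref{lem:compare} therefore applies to the set of all $b(t)$-special spheres, with $w$ the mass.

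The same lemma, with Lemma~\ref{lem:roots}(3), shows that every stable spherical object is a special sphere. By Lemma~\ref{lem:mukai}, the stable factors of a rigid object form a special filtration.

\emph{Uniqueness.} For the distinguished component of the stability manifold, compare \cite{Huy12}. We may assume that $\Omega$ is holomorphic, so that $Z_b$ is conformal on its positive plane.

Every vector of $N$ can be moved by an isometry of $U^{\oplus2}$ into the complement of one copy of $U$. So each rational isotropic vector $u$ is orthogonal to a root $\delta$. Considering the roots $\delta+nu$, we see that rays of roots accumulate on every isotropic ray of $N_\bR$.

Let $\sigma$ and $\sigma'$ be adapted to $b$. Let $E$ be $\sigma'$-semistable of phase $\phi$, and let $A$ be a first $\sigma$-stable factor of $E$, of phase $\psi$. Choose an isotropic $x\in N_\bR$ such that $Z_b(x)$ has phase $\psi-\frac34$ and the component of $x$ in $\ker Z_b$ is orthogonal to $[A]$. Then $x\cdot[A]<0$. Approximate the ray of $x$ by that of a root and apply Lemma~\ref{lem:roots}(3). We find a special sphere $S$ with phase in $(\psi-\frac45,\psi-\frac12)$ and $\chi(S,A)>0$.

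The space $\Hom^*(S,A)$ lies in degrees $0$ and $1$, so there is a nonzero map $S\to A$. Its composite with $A\to E$ is nonzero, because the fibre of $A\to E$ has $\sigma$-phases at most $\psi-1$. Since $S$ is $\sigma'$-stable, we get $\psi\leq\phi+\frac45$. Exchanging $\sigma$ and $\sigma'$, and applying this bound to the last $\sigma$-factor of $E$, shows that the $\sigma$-phases of $E$ are also at least $\phi-\frac45$. The two slicings are thus at distance less than $1$, and $\sigma=\sigma'$ by \cite[Lemma~6.4]{Bri07}.
\end{proof}

\begin{cor}
\label{cor:main}
Let $(X,\omega,\Omega)$ be a polarized K3 surface with its Ricci-flat K\"ahler form.
\begin{enumerate}
\item A graded Lagrangian sphere $L$ is isomorphic to a special Lagrangian sphere if and only if it is stable.
\item Every $L$ has a special filtration. The factors are unique up to order, their classes add up to $[L]$, and their phases lie in the range of $\vartheta|_L$.
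\item For every object of $\cD$, the class of each stable factor is a sum of classes of special Lagrangian submanifolds of the phase of that factor.
\end{enumerate}
\end{cor}

\begin{proof}
Parts (1) and (2) follow from Theorem~\ref{thm:main} and \eqref{eq:bounds}. A stable object $A$ has $[A]^2=\dim\Hom^1(A,A)-2\geq-2$. By \cite[Proposition~2.7]{LLS20}, a Lagrangian class of square at least $-2$ is a sum of classes of special Lagrangians of one phase. This gives (3).
\end{proof}

\begin{rmk}
Suppose that $[L]$ is not a sum of two or more roots whose periods have phases in the range of $\vartheta|_L$. Then the filtration in (2) has a single factor, so $L$ is isomorphic to a special Lagrangian sphere. This criterion involves only the lattice $N$, the period, and the phase function of $L$.
\end{rmk}

\begin{thebibliography}{BHPV04}
\small

\bibitem[ATV90]{ATV90} M.~Artin, J.~Tate, and M.~Van den Bergh, \emph{Some algebras associated to automorphisms of elliptic curves}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

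\bibitem[AZ94]{AZ94} M.~Artin and J.~J. Zhang, \emph{Noncommutative projective schemes}, Adv. Math. \textbf{109} (1994).

\bibitem[BHPV04]{BHPV04} W.~Barth, K.~Hulek, C.~Peters, and A.~Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[BR75]{BR75} D.~Burns and M.~Rapoport, \emph{On the Torelli problem for k\"ahlerian K-3 surfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{8} (1975).

\bibitem[Bri07]{Bri07} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. \textbf{166} (2007).

\bibitem[Bri08]{Bri08} T.~Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. \textbf{141} (2008).

\bibitem[BW74]{BW74} D.~Burns and J.~Wahl, \emph{Local contributions to global deformations of surfaces}, Invent. Math. \textbf{26} (1974).

\bibitem[HK25]{HK25} P.~Hacking and A.~Keating, \emph{Homological mirror symmetry for projective K3 surfaces}, arXiv:2503.05680.

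\bibitem[HL82]{HL82} R.~Harvey and H.~B. Lawson, \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982).

\bibitem[HLS16]{HLS16} D.~Halpern-Leistner and I.~Shipman, \emph{Autoequivalences of derived categories via geometric invariant theory}, Adv. Math. \textbf{303} (2016).

\bibitem[HMS08]{HMS08} D.~Huybrechts, E.~Macr\`i, and P.~Stellari, \emph{Stability conditions for generic K3 categories}, Compos. Math. \textbf{144} (2008).

\bibitem[Huy12]{Huy12} D.~Huybrechts, \emph{Stability conditions via spherical objects}, Math. Z. \textbf{271} (2012).

\bibitem[IU05]{IU05} A.~Ishii and H.~Uehara, \emph{Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces}, J. Differential Geom. \textbf{71} (2005).

\bibitem[Joy15]{Joy15} D.~Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. \textbf{2} (2015).

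\bibitem[KS26]{KS26} A.~Kapota and J.~P. Solomon, \emph{Toward the abelian category of positive Lagrangians}, arXiv:2611.17282.

\bibitem[LLS20]{LLS20} K.-W. Lai, Y.-S. Lin, and L.~Schaffler, \emph{Decomposition of Lagrangian classes on K3 surfaces}, arXiv:2001.00202.

\bibitem[LO20]{LO20} J.~D. Lotay and G.~Oliveira, \emph{Special Lagrangians, Lagrangian mean curvature flow and the Gibbons--Hawking ansatz}, arXiv:2002.10391.

\bibitem[Min12]{Min12} H.~Minamoto, \emph{Ampleness of two-sided tilting complexes}, Int. Math. Res. Not. (2012).

\bibitem[MS17]{MS17} E.~Macr\`i and B.~Schmidt, \emph{Lectures on Bridgeland stability}, Moduli of curves, Springer, 2017.

\bibitem[Oh11]{Oh11} Y.-G. Oh, \emph{Seidel's long exact sequence on Calabi--Yau manifolds}, Kyoto J. Math. \textbf{51} (2011).

\bibitem[Sei00]{Sei00} P.~Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France \textbf{128} (2000).

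\bibitem[Sei08]{Sei08} P.~Seidel, \emph{Lectures on four-dimensional Dehn twists}, Lecture Notes in Math. \textbf{1938}, Springer, 2008.

\bibitem[Sei15]{Sei15} P.~Seidel, \emph{Homological mirror symmetry for the quartic surface}, Mem. Amer. Math. Soc. \textbf{236} (2015).

\bibitem[SS20]{SS20} N.~Sheridan and I.~Smith, \emph{Symplectic topology of K3 surfaces via mirror symmetry}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem[Sto26]{Sto26} J.~Stoppa, \emph{A Thomas--Yau--Joyce result for Lagrangian spheres in K3 surfaces}, arXiv:2609.39554.

\bibitem[SY13]{SY13} Y.~Sekiya and K.~Yamaura, \emph{Tilting theoretical approach to moduli spaces over preprojective algebras}, Algebr. Represent. Theory \textbf{16} (2013).

\bibitem[Tho01]{Tho01} R.~P. Thomas, \emph{Moment maps, monodromy and mirror manifolds}, arXiv:math/0104196.

\bibitem[TY02]{TY02} R.~P. Thomas and S.-T. Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. \textbf{10} (2002).

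\end{thebibliography}
\end{document}
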